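\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\St}{\mathbb S^{2}}
\newcommand{\rp}{\mathbb RP^{2}}
\newcommand{\To}{\mathbb T^{2}}
\newcommand{\Kb}{\mathbb K^{2}}
\newcommand{\T}{\mathcal T}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\pcd}{\underline{\operatorname{cd}}\,}
\newcommand{\Int}{\operatorname{Int}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title{Spines of minimal dimension for Teichm\"uller spaces, and the proper geometric dimension of the braid groups of $\St$ and $\rp$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent\emph{Let $S$ be a closed surface, orientable or not, with $n>\chi(S)$ marked points. The virtual cohomological dimension of its mapping class group was computed by Harer and Ivanov, and that of the braid groups of $\St$ and $\rp$ by Gon\c{c}alves and Guaschi. We prove that this dimension is always realised inside Teichm\"uller space: there is a cocompact deformation retract of that dimension which is invariant under all mapping classes, including those that permute the marked points or reverse orientation. It follows that all of these groups have a cocompact classifying space for proper actions of dimension equal to their virtual cohomological dimension. This was open for $B_4(\rp)$, $B_5(\rp)$ and five non-orientable mapping class groups. The main tool is a general theorem that produces equivariant deformation retracts of a manifold from a bound on Bredon cohomological dimension.}
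\end{abstract}

\section{Introduction}

Let $S$ be a closed, connected surface, and let $n\geq 0$ satisfy $n>\chi(S)$. We write $G(S,n)$ for the group of isotopy classes of \emph{all} homeomorphisms of $S$ that preserve an $n$-point set, and $\T(S,n)$ for the corresponding Teichm\"uller space, whose dimension is $2n-3\chi(S)$. The torus, the Klein bottle and the non-orientable surface of genus $g$ are denoted by $\To$, $\Kb$ and $N_g$. The ordered configuration space of $S$ is $F_n(S)$, and $B_n(S)$ and $P_n(S)$ are the full and pure braid groups. If $S=\St$ or $\rp$, there is a homomorphism
\begin{equation}\label{eq:braid}
B_n(S)\longrightarrow G(S,n)
\end{equation}
whose kernel has order $2$ and whose image has index at most $2$~\cite{Sc}. Gon\c{c}alves and Guaschi proved that the virtual cohomological dimension of these groups is $n-3$ for $\St$ and $n-2$ for $\rp$~\cite[Theorem~5 and Corollary~6]{GG}. In general, by results of Harer~\cite{H} and Ivanov~\cite{Iv}, $\vcd G(S,n)$ is equal to
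\begin{equation}\label{eq:vcd}
d(S,n)=\begin{cases} n-3 & \text{if $S=\St$}\\ -2\chi(S)-1 & \text{if $n=0$}\\ n-2\chi(S) & \text{otherwise.}\end{cases}
\end{equation}

These numbers only take account of torsion-free subgroups, and one may ask for them to be realised by a space on which the whole group acts. A \emph{model} for a group $G$ will mean a $G$-CW-complex $X$ with finite stabilisers such that $X^H$ is contractible for every finite subgroup $H$. The least dimension of a model is the \emph{proper geometric dimension} of $G$. Its algebraic counterpart is the Bredon cohomological dimension $\pcd G$ for the family of finite subgroups, and $\vcd G\leq \pcd G\leq \dim X$ for every model $X$. A \emph{spine} of $X$ is an equivariant strong deformation retract of $X$ that is $G$-homeomorphic to a cocompact simplicial $G$-complex. A spine of a model is again a model, and $\T(S,n)$ is a model for $G(S,n)$.

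Abstract cocompact models of dimension $d(S,n)$ were obtained for the orientation-preserving groups of orientable surfaces by Aramayona and Mart\'{\i}nez-P\'erez~\cite{AM} and by Colin, Jim\'enez Rolland, Le\'on \'Alvarez and S\'anchez Salda\~na~\cite{C2}. Non-orientable surfaces were treated by Hidber, S\'anchez Salda\~na and Trujillo-Negrete~\cite{HST} and in the recent paper~\cite{C4}, which leave open the cases
\begin{equation}\label{eq:open}
(S,n)=(\rp,4),\ (\rp,5),\ (\Kb,2),\ (N_4,0),\ (N_5,0).
\end{equation}
Much less is known about spines. Harer's construction gives one of dimension $d(S,n)$ if $n=1$ (see~\cite{C3} for non-orientable $S$), and also for the pure mapping class groups of $\St$. If $n\geq 2$, it is not invariant under permutations of the marked points, and for orientable $S\neq\St$ its dimension is $d(S,n)+1$, as was pointed out in~\cite{C1}. For orientable $S$ and $n=0$, the existence of a spine of minimal dimension is a question of Bridson and Vogtmann~\cite{BV}. A positive answer is given in a preprint of Irmer~\cite{Ir} by a study of Thurston's spine; see also~\cite{ACIS} for genus $2$. Our methods are different, and do not use these two papers.

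The purpose of this paper is to settle the problem for all surfaces.

\begin{thm}\label{th:main}
Let $S$ be a closed, connected surface, and let $n\geq 0$ satisfy $n>\chi(S)$. Then $\T(S,n)$, with the action of $G(S,n)$, has a spine of dimension $d(S,n)$.
\end{thm}

By~\eqref{eq:vcd}, no smaller dimension is possible. We deduce the following strengthening of the theorem of Gon\c{c}alves and Guaschi.

\begin{cor}\label{cor:gd}\mbox{}
\begin{enumerate}[(a)]
\item Every finite-index subgroup of $G(S,n)$ has a cocompact model of dimension $d(S,n)$. This includes the five cases~\eqref{eq:open}.
\item If $n\geq 3$ (resp.\ $n\geq 2$) then $B_n(\St)$ and $P_n(\St)$ (resp.\ $B_n(\rp)$ and $P_n(\rp)$) have a cocompact model of dimension $n-3$ (resp.\ $n-2$).
\end{enumerate}
In each case, this is the proper geometric dimension of the group.
\end{cor}

In Section~\ref{sec:cd}, we collect some estimates for $\pcd G$. In Section~\ref{sec:trade}, we prove the following result, which reduces the existence of spines to algebra, apart from low dimensions.

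\begin{thm}\label{th:trade}
Let $G$ be a virtually torsion-free group that acts smoothly, properly and cocompactly on a manifold $\overline X$, possibly with boundary. Suppose that the interior $X$ of $\overline X$ is a model for $G$. Then $X$ has a spine of dimension at most $\max\{\pcd G,\ \min(3,\dim X-1)\}$.
\end{thm}

The algebra in the proof is the classical trading of cells, which yields abstract models~\cite[Theorem~13.19]{Lu}, and the use of handle slides is inspired by Wall~\cite{Wa}. The point is to carry out the trading inside $X$, in all of the isotropy strata at once. We delete cells instead of cancelling them, so the Whitney trick is not needed, and there is no hypothesis on the codimensions or the fundamental groups of the strata.

There are six pairs $(S,n)$ for which $d(S,n)<\min(3,\dim\T(S,n)-1)$. For these, we construct spines directly in Section~\ref{sec:low}.

\begin{prop}\label{prop:low}
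Theorem~\ref{th:main} holds for $(N_3,0)$, $(\rp,3)$, $(\rp,4)$, $(\St,5)$, $(\To,2)$ and $(\Kb,2)$.
\end{prop}

Finally, in Section~\ref{sec:mcg}, we compute the Bredon cohomological dimension.

\begin{thm}\label{th:cd}
For all $S$ and $n$ as above, $\pcd G(S,n)=d(S,n)$.
\end{thm}

Many cases of Theorem~\ref{th:cd} are contained in~\cite{AM,C2,C4,HST}, but those of~\eqref{eq:open} are not, and we also need to allow reversal of orientation. We give a proof that covers all of the cases.

\section{Some properties of the Bredon cohomological dimension}\label{sec:cd}

Let $\Gamma$ be a torsion-free normal subgroup of finite index in $G$, and let $X$ be a finite-dimensional model for $G$. The finite subgroups of $G$ have bounded order. For such a subgroup $K$, set $WK=N_G(K)/K$, $\Gamma_K=\Gamma\cap N_G(K)$ and $v(K)=\vcd N_G(K)$. Since $[\Gamma_K,K]\subset\Gamma\cap K$ is trivial, $\Gamma_K$ centralises $K$. In particular, $\Gamma_L\subset \Gamma_K$ if $K\subset L$.

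A point or a cell is \emph{of type $K$} if its stabiliser is exactly $K$. The cells of type $K$ form a basis of the complex of free $\Z[WK]$-modules
\[
C_*(X;K)=C_*\Bigl(X^K,\bigcup_{L\supsetneq K}X^L\Bigr),
\]
whose chain homotopy type does not depend on the model. Let $\delta(K)$ be the largest degree in which $\operatorname{Hom}_{WK}(C_*(X;K),M)$ has non-zero cohomology for some module $M$, or $-\infty$ if there is none. We may replace $WK$ by its finite-index subgroup $\Gamma_K$ in this definition, by Shapiro's lemma and the surjectivity of the transfer in the top degree.

If $K\subsetneq L$, let $(K,L)$ be the poset of subgroups lying strictly between them. We set $h(K,L)=-\infty$ if $(K,L)$ is contractible. Otherwise, $h(K,L)-2$ is the least dimension of a complex homotopy equivalent to $(K,L)$, the empty set having dimension $-1$. Set $h(K,K)=0$. Note that $h(K,L)$ is at most the number of prime factors of $[L:K]$, counted with multiplicity.

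The next proposition is essentially known; see~\cite{DM}, \cite{ADMS} and~\cite{CK,AM} for the ideas behind the three parts.

\begin{prop}\label{prop:delta}
With $K$ and $L$ ranging over the finite subgroups of $G$:
\begin{enumerate}[(a)]
\item $\pcd G=\max_K\delta(K)$, and $\delta(K)\leq\dim X^K$.
\item $\delta(K)\leq\max\{v(K),\ 1+\max_{L\supsetneq K}\delta(L)\}$.
\item $\delta(K)\leq\max_{L\supset K}\,(v(L)+h(K,L))$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The complex $\operatorname{Hom}_{WK}(C_*(X;K),M)$ computes Bredon cohomology with coefficients concentrated on the conjugacy class of $K$. Every coefficient system has a finite filtration, by the order of the subgroups, whose quotients are products of such systems. The last inequality is clear.

(b) Filtered by the order of the stabilisers, the chain complex of $\bigcup_{L\supsetneq K}X^L$ has quotients that are sums of complexes $C_*(X;L)$ induced from $\Gamma_L$ to $\Gamma_K$. Its cohomology over $\Gamma_K$ thus vanishes above $\max\delta(L)$. That of $X^K$ vanishes above $v(K)$. Now use the exact sequence of the pair.

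(c) Form the double complex $\bigoplus C_*(X^{L_p})$, summed over the chains $K=L_0\subsetneq\cdots\subsetneq L_p$, whose second differential is the alternating sum of the omissions of $L_1,\ldots,L_p$. A cell of type $L\supsetneq K$ contributes the augmented chain complex of $(K,L)\cup\{L\}$, which is acyclic. So the total complex, which is free over $\Gamma_K$, is equivalent to $C_*(X;K)$. Filter it by the order of $L_p$. The quotients are sums of complexes induced from $\Gamma_L$, namely $C_*(X^L)$ tensored with the augmented chain complex of $(K,L)$ shifted by two degrees (or with $\Z$ if $L=K$). As $\Gamma_L$ acts trivially on the second factor, their cohomology vanishes above $v(L)+h(K,L)$.
\end{proof}

\begin{prop}\label{prop:strata}\mbox{}
\begin{enumerate}[(a)]
\item Let $B$ be a $G$-CW-complex such that $B^H$ is contractible for all finite $H$. Then $\pcd G\leq\max_\sigma(\dim\sigma+\pcd G_\sigma)$, where $\sigma$ ranges over the cells of $B$.
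\item Let $X$ be a smooth $G$-manifold that is a model, and suppose that it is the disjoint union of invariant submanifolds $Z_1,\ldots,Z_r$ such that each $U_i=Z_1\cup\cdots\cup Z_i$ is open. If $Z_i$ has codimension $q_i$, and deformation retracts equivariantly onto an invariant submanifold of dimension $j_i$, then $\pcd G\leq\max_i(q_i+j_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
For~(a), filter the model $X\times B$ by the skeleta of $B$. For~(b), excision shows that $(U_i,U_{i-1})$ has the Bredon cohomology of a $q_i$-disc bundle over a $j_i$-manifold relative to its sphere bundle. This vanishes above $q_i+j_i$.
\end{proof}

\section{The existence of spines in manifolds}\label{sec:trade}

We use standard facts about regular neighbourhoods, general position and handle slides, for which we refer to~\cite{RS}.

\begin{proof}[Proof of Theorem~\ref{th:trade}]
Identify $X$ with the union of $\overline X$ and an open external collar. By Illman's theorem~\cite{Il}, applied to the action of $G/\Gamma$ on $\overline X/\Gamma$, we may triangulate $X$ equivariantly so that $\overline X$ is a subcomplex and each $X^K$ is a PL manifold. We always subdivide so that the stabiliser of a simplex fixes it pointwise. Let $X_K$ be the set of points of type $K$. It is open in $X^K$, and $WK$ acts freely and properly on it.

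Call a cocompact invariant subpolyhedron $Y$ of $X$ \emph{good} if $Y^H$ is contractible for all finite $H$. For instance, $\overline X$ is good. By the equivariant Whitehead theorem, a good subpolyhedron is a spine. So it suffices to prove the following claim.

\medskip
\emph{Let $Y$ be good and of dimension $k>\pcd G$. If $k\geq 4$ or $k=\dim X$ then there is a good subpolyhedron of dimension at most $k-1$.}
\medskip

Subdivide so that $Y$ is a subcomplex. It is a model, and $\delta(K)<k$ for all $K$. We say that $K$ is \emph{large} if $\dim X^K>k$, and \emph{small} otherwise. All choices below are made for one $K$ in each conjugacy class, and are then translated by $G$.

\medskip\noindent\emph{Step 1: small types.} Suppose that $\dim X^K=k$. A $(k-1)$-simplex of type $K$ is a face of at most two $k$-simplices of $Y^K$, and these are of type $K$. Form a finite graph whose vertices are a root and the $WK$-orbits of $k$-simplices of $Y$ of type $K$. An orbit of $(k-1)$-simplices of type $K$ with two such cofaces gives an edge joining the corresponding vertices, and an orbit with exactly one gives an edge to the root.

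This graph is connected. Indeed, every coboundary in $\operatorname{Hom}_{WK}(C_k(Y;K),\Z/2)$ sums to zero over a component that misses the root, whereas every $k$-cochain is a coboundary. Choose a spanning tree, and \emph{discard} the $(k-1)$-simplices that correspond to its edges. All other $(k-1)$-simplices of $Y$, of whatever type, are said to be \emph{retained}.

If $k=\dim X$ then the type of every $k$-simplex is the kernel of the action. Working outwards from the root, we may collapse all of the $k$-simplices equivariantly through the discarded faces, which proves the claim in this case. From now on, let $k\geq 4$.

\medskip\noindent\emph{Step 2: large types.} Let $K$ be large. The identity of $C_k(Y;K)$ is a $k$-cocycle, hence a coboundary. So there is a $WK$-homomorphism
\[
\rho_K\colon C_{k-1}(Y;K)\longrightarrow C_k(Y;K)\quad\text{with}\quad\rho_K\circ\partial=\operatorname{Id}.
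\]
The complex $C_*(Y;K)$ is a direct sum indexed by the components of $Y\cap X_K$. Replacing $\rho_K$ by its diagonal part, we may assume that it preserves each summand.

In each $k$-simplex $c$ of $Y$ of large type, choose a linear $(k-1)$-simplex $f_c$ that has a vertex in common with $c$ and otherwise lies in its interior. We choose and orient these simplices equivariantly. Set
\[
Z=Y^{(k-2)}\cup\bigcup_c\partial f_c.
\]
Take an equivariant subdivision of $X$ in which the $f_c$ are subcomplexes and $Z$ is a full subcomplex. Let $\varphi\colon X\to[0,1]$ be the simplicial map with $\varphi^{-1}(0)=Z$, and set $W=\varphi^{-1}[0,\frac12]$ and $F=\varphi^{-1}(\frac12)$. Then each $W^K$ is a regular neighbourhood of $Z^K$ in $X^K$, with boundary $F^K$. The phrase `simplex of $Y$' will continue to refer to the previous triangulation.

Let $a$ be a $(k-1)$-simplex of $Y$ or one of the $f_c$, and let $K$ be its type. Then $D_a=a\setminus\Int W$ is a $(k-1)$-disc, properly embedded in the manifold $X_K\setminus\Int W$. It is locally flat, because an open simplex has a product neighbourhood in $X^K$, and so it has a product neighbourhood too. These discs are pairwise disjoint.

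\medskip\noindent\emph{Step 3: sliding the discs.} Let $K$ be large, let $e$ be a $(k-1)$-simplex of $Y$ of type $K$, and let $c$ occur in $\rho_K(e)$. We first check that $\partial D_e$ and $\partial D_{f_c}$ lie in the same component of $F\cap X_K$.

The join lines identify $\Int W\setminus Z$ with $F\times(0,1)$ and preserve types, and $Z\cap X_K$ has codimension at least $3$ in $X_K$. So it suffices to connect the interiors of $e$ and $c$ within $X_K\cap\Int W$. For each simplex $a$ of $Y$, the set $a\cap Z$ is non-empty and connected, and $a\cap W$ is a regular neighbourhood of it in $a$. Hence $\mathring a\cap\Int W$ is non-empty and connected. Its closure contains $\mathring b\cap \Int W$ for every face $b$ of $a$. Since $e$ and $c$ lie in the same component of $Y\cap X_K$, they are linked by a sequence of incident simplices of $Y$ of type $K$, and the assertion follows.

For one $e$ in each $WK$-orbit, write $\rho_K(e)=\sum_i\pm c_i$, with repetitions allowed. For each term, take a parallel copy of $D_{f_{c_i}}$, and an arc in $F\cap X_K$ from $\partial D_e$ to the boundary of this copy. The quotient $(F\cap X_K)/WK$ is a manifold of dimension at least $k$, in which we have finitely many disjoint $(k-2)$-spheres. By general position, we may assume that the arcs project to disjoint embedded arcs that meet these spheres only at their endpoints.

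Now form boundary connected sums along thin bands that follow the arcs. The codimension is at least $2$, so each sum may be taken with either sign. These are ordinary handle slides in the manifold $(X_K\setminus\Int W)/WK$. They yield an invariant family of disjoint, properly embedded discs $D'_e\subset X_K\setminus\Int W$ such that
\begin{equation}\label{eq:slide}
[\partial D'_e]=\partial e+\sum_i\pm\,\partial f_{c_i}\quad\text{in}\quad H_{k-2}(W^K)=H_{k-2}(Z^K).
\end{equation}
If $e$ is retained and of small type, set $D'_e=D_e$. Discs of different types lie in different strata, so they are disjoint. Let $V$ be the union of $W$ and the discs $D'_e$ for all retained $e$.

\medskip\noindent\emph{Step 4: $V$ is good.} Let $H$ be finite, and write $C_j=C_j(Y^H)$. Let $B\subset C_{k-1}$ be spanned by the retained simplices, and let $A\subset C_k$ be spanned by the simplices of large type. Define $\rho\colon C_{k-1}\to A$ to be $\rho_K$ on the simplices of large type $K$, and zero on the others.

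The space $W^H\simeq Z^H$ is the $(k-2)$-skeleton of the contractible complex $Y^H$, with some $(k-2)$-spheres attached at vertices. Since $k\geq 4$, it is simply connected. Its only reduced homology is
\[
H_{k-2}(Z^H)\cong (C_{k-1}/\partial C_k)\oplus A,
\]
where $c\in A$ corresponds to $\partial f_c$. We obtain $V^H$ by attaching one $(k-1)$-cell for each basis element of $B$. By~\eqref{eq:slide}, $V^H$ is contractible provided that the map
\[
B\oplus C_k\longrightarrow C_{k-1}\oplus A,\qquad (x,y)\longmapsto(x+\partial y,\ \rho x)
\]
is bijective. This map is triangular for the finite filtration by the order of the stabilisers, so we need only consider its diagonal block at each $K\supset H$.

If $K$ is large, this block has the inverse $(u,w)\mapsto(u-\partial y,\,y)$, where $y=\rho_Ku-w$. If $\dim X^K=k$, it is bijective because, modulo the retained simplices, $\partial$ is the incidence matrix of a forest of finite rooted trees. If $\dim X^K<k$, it is the identity. So $V$ is good.

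\medskip\noindent\emph{Step 5: thinning $W$.} Let $E\subset F$ be the union of the spheres $\partial D'_e$. We construct an invariant polyhedron $R$ of dimension at most $k-1$ such that $Z\cup E\subset R\subset W$ and $R\hookrightarrow W$ is a $G$-homotopy equivalence. This is Zeeman's construction of the trail of a collapse~\cite{Z}.

The set $W\setminus Z$ is covered by the convex cells $\sigma\cap W$, where $\sigma$ is a simplex of the subdivision on which $\varphi$ is not constant. Treat these cells in order of decreasing dimension. Radial projection from an interior point of $\sigma$ with $\varphi>\frac12$ retracts $\sigma\cap W$ onto $\partial\sigma\cap W$. Replace $\sigma\cap W$ by the union of $\partial\sigma\cap W$ and the segments that join the points of $E\cap\sigma$ to their projections. Then replace $E\cap\sigma$ by its projection, and continue.

Projective maps take polyhedra to polyhedra, so $E$ remains a polyhedron of dimension at most $k-2$, and the segments form a polyhedron of dimension at most $k-1$. Each replacement is a deformation retraction, since the new set also retracts radially onto $\partial\sigma\cap W$. The stabiliser of $\sigma$ fixes it pointwise, so all of this may be done equivariantly. What remains at the end is $R$.

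The union of $R$ and the discs $D'_e$ is $G$-homotopy equivalent to $V$. It is therefore good, and its dimension is at most $k-1$. This proves the claim and the theorem.
\end{proof}

\begin{rems}\mbox{}
\begin{enumerate}[(a)]
\item Let $G$ be an arithmetic subgroup of a connected semisimple $\mathbb Q$-group, and let $X$ be the symmetric space. The Borel--Serre bordification, with its corners rounded, satisfies the hypotheses of Theorem~\ref{th:trade}, and $\pcd G=\vcd G$ by~\cite{ADMS,La}. So $X$ has a spine of dimension $\vcd G$ whenever $\vcd G\geq 3$. For such groups, this answers a question raised in~\cite{ADMS}.
\item The spine depends on many choices, and we do not assert that $\overline X$ collapses onto it.
\end{enumerate}
\end{rems}

\section{The spines of $\T(S,n)$ in low dimensions}\label{sec:low}

From now on, we write $G=G(S,n)$ and $\T=\T(S,n)$. The group $G$ is virtually torsion free, and it acts smoothly and properly on $\T$, which is the universal cover of the moduli orbifold. For each finite subgroup $L$, the set $\T^L$ is non-empty and contractible~\cite{K,Wo}, and it is the Teichm\"uller space of the quotient orbifold. For non-orientable $S$, these facts are obtained from the orientation double cover.

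The action satisfies the hypotheses of Theorem~\ref{th:trade}. To see this, choose $\varepsilon>0$ so that simple closed geodesics shorter than $\varepsilon$ are disjoint. Let $\psi$ be a smooth function on $(0,\infty)$ that tends to infinity at $0$, has negative derivative on $(0,\varepsilon)$, and vanishes on $[\varepsilon,\infty)$. Let $\Psi=\sum_\gamma\psi(\ell_\gamma)$, the sum being over the simple closed geodesics. By Mumford's compactness theorem, $\Psi$ is proper on $\T/G$. It has no critical points where it is positive, since the lengths of disjoint curves are part of a system of Fenchel--Nielsen coordinates. An invariant gradient flow thus identifies $\T$ with the interior of $\{\Psi\leq 1\}$.

Suppose that $\T$ is decomposed invariantly into open simplices, as a simplicial complex from which a subcomplex has been removed. Then the order complex of the poset of these simplices is a spine, called the \emph{dual complex}: in the barycentric subdivision, one shrinks to zero the coordinates of the removed faces. Such a decomposition of a finite cover of the moduli orbifold lifts to $\T$ if the isotropy is constant on each open simplex.

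\begin{proof}[Proof of Proposition~\ref{prop:low}]\mbox{}

\medskip\noindent(a) \emph{The case $(N_3,0)$.} The orientation double cover has genus $2$. Its hyperelliptic involution descends to a central element of $G$ that acts trivially on $\T$, and the quotient of $N_3$ is a disc with three cone points. So the moduli space is that of three distinct points in the hyperbolic plane, up to isometry. Labelled triples are parametrised by their mutual distances, which are positive and satisfy the triangle inequalities, and the collinear triples are mirror points. Scaling the distances so that their sum is $1$ retracts this space onto a triangle without its vertices. Thus $\T$ retracts equivariantly onto a union of ideal triangles, whose dual complex has dimension~$1$.

\medskip\noindent(b) \emph{The cases $(\rp,3)$ and $(\rp,4)$.} The conformal group of $\rp$ is $SO(3)$. Represent the marked points by unit vectors $u_i\in\R^3$ with $u_i\neq\pm u_j$. Modulo $O(3)$, these form a finite regular cover $U$ of the moduli orbifold, whose deck group acts by permutations and changes of sign. The points of $U$ are determined by the Gram matrices $(g_{ij})$. The isotropy has order $2$ in rank $2$, and is trivial in rank $3$.

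We use the coordinates $x_{ij}=\frac2\pi\arcsin g_{ij}$ for $i<j$, which are familiar from the theory of correlation matrices~\cite{Lau}. For $\epsilon\in\{\pm1\}^n/\pm1$, call the point $(\epsilon_i\epsilon_j)_{i<j}$ a \emph{cut vector}. If $n=3$, the spherical triangle inequalities say that $U$ is the tetrahedron spanned by the four cut vectors, with its edges removed. The dual complex has dimension $1$.

Let $n=4$, and let $\mathcal E\subset\R^6$ be the set of all positive semi-definite $4\times4$ matrices with unit diagonal, in the coordinates $x$. For $0\leq t<1$ and $|g|\leq1$, we have
\[
\sin(t\arcsin g)=\sum_{m\geq0}\frac{t(1-t^2)(9-t^2)\cdots((2m-1)^2-t^2)}{(2m+1)!}\,g^{2m+1}.
\]
The coefficients are non-negative, and their sum is less than $1$. By the Schur product theorem, if $x\in\mathcal E$ then $tx$ corresponds to a positive definite matrix. So each ray from $0$ meets the set $\partial\mathcal E$ of singular matrices exactly once.

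There are four even and four odd cut vectors, according to the sign of $\epsilon_1\epsilon_2\epsilon_3\epsilon_4$. They span tetrahedra $\Delta_+$ and $\Delta_-$, centred at $0$, in the complementary subspaces $(x_{12},x_{13},x_{14})=\pm(x_{34},x_{24},x_{23})$. Radial projection is therefore an equivariant homeomorphism from $\partial\mathcal E$ to the join $J=\partial\Delta_+*\partial\Delta_-$. We say that a simplex of $J$ has \emph{shape} $(a,b)$ if it has $a$ even and $b$ odd vertices.

Now $U$ is the complement in $\partial\mathcal E$ of the twelve sets $x_{ij}=\pm1$. By the case $n=3$, each of these is the tetrahedron spanned by the cut vectors that it contains, and it has shape $(2,2)$. The matrices of rank $2$ also form open simplices of shape $(2,2)$. Indeed, for four lines in a plane, the $x_{ij}$ are affine functions of the four consecutive angles, and the extreme points are four cut vectors of alternating parity. All of these simplices are fixed by the radial projection. So we obtain a decomposition of $U$ that lifts to $\T$.

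Every simplex of shape $(2,1)$ is removed. For up to symmetry, its even vertices are given by $(1,1,1,1)$ and $(1,1,-1,-1)$, and its odd vertex satisfies $x_{12}=1$ or $x_{34}=1$. The same holds for shape $(1,2)$. Up to interchanging $a$ and $b$, the simplices of $\T$ thus have shapes $(3,0)$, $(3,1)$, $(2,2)$, $(3,2)$ and $(3,3)$.

A simplex of shape $(3,1)$ or $(1,3)$ has just one proper face in $\T$. Sending it to this face, and fixing the other simplices, defines a decreasing map of posets. Hence the dual complex retracts equivariantly onto the order complex of the other simplices. The longest chains that remain are of the form $(3,0)<(3,2)<(3,3)$ or $(2,2)<(3,2)<(3,3)$, so this spine has dimension~$2$.

\medskip\noindent(c) \emph{The cases $(\St,5)$ and $(\To,2)$.} Let $M$ be the space of five ordered distinct points of the Riemann sphere modulo M\"obius transformations. It has universal cover $\T(\St,5)$, and the group $Q=S_5\times\Z_2$ acts on it by relabelling and conjugation. We use the classical partition of $M$ into \emph{flat cells}, \emph{walls} and \emph{chambers} (\emph{cf.}~\cite{Y}). These are the components of the sets on which five, exactly four, or no four of the points lie on a circle.

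A flat cell is an open disc. Its stabiliser has contractible fixed sets, and fixes the regular pentagon, which we take as the centre of the cell.

On the closure of a wall, we may normalise the four concyclic points to be $\pm e^{\pm is}$, where $0<s<\pi/2$. The fifth point $w$ ranges over the closed unit disc minus these four points. In the coordinates $(s,w)$, the stabiliser of the wall acts affinely, and it fixes the centre $(\pi/4,0)$.

In a chamber, Radon's theorem gives a unique pair of points whose chord crosses the triangle spanned by the other three points $z_1,z_2,z_3$. If this pair is sent to $\{0,\infty\}$, the condition is that $0$ lies inside the plane triangle $z_1z_2z_3$. As coordinates, take the three angles $\alpha_i$ subtended at $0$, and $(\log|z_i|)\in\R^3/\R$. The chamber is then the interior of
\[
\{\alpha\mid \alpha_i\leq\pi,\ \alpha_1+\alpha_2+\alpha_3=2\pi\}\times\R^3/\R.
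\]
Its closure in $M$ is this whole set, minus three lines that lie over the vertices of the triangle. The boundary consists of three walls and six flat cells. The stabiliser again acts affinely, and it fixes the centre, where $\alpha_i=2\pi/3$ and $|z_1|=|z_2|=|z_3|$.

Start with the centres of the flat cells. In each closed wall, and then in each closed chamber, add the linear cone from the centre over what has already been constructed in the boundary. These cones are embedded, because each open cell is the interior of a convex set. We obtain a compact, $Q$-invariant complex $Y$ of dimension $2$.

Everything is subanalytic, so $M$ has an equivariant triangulation in which $Y$ and the closed cells are subcomplexes. If $H\subset Q$ preserves a cell $\sigma$ then $\overline\sigma^H$ and $(Y\cap\overline\sigma)^H$ are both contractible; for walls and chambers, they are star-shaped. By induction over the cells, $Y^H\hookrightarrow M^H$ is a homotopy equivalence for every $H$. So $Y$ lifts to a spine of $\T(\St,5)$.

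The quotient by the involution of $\To$ that exchanges the two marked points and has four fixed points identifies $\T(\To,2)$ with $\T(\St,5)$. The group $G(\To,2)$ acts through a finite-index subgroup of $G(\St,5)$, so the same spine serves for $(\To,2)$.

\medskip\noindent(d) \emph{The case $(\Kb,2)$.} Write $\Kb=\R^2/\langle(x,y)\mapsto(x,y+1),\ (x,y)\mapsto(x+1,-y)\rangle$. Its conformal structures are given by the metrics $dx^2+\lambda\,dy^2$, where $\lambda>0$. They all have the same one-dimensional isometry group $\mathcal A$, consisting of the maps $(x,y)\mapsto(\pm x+t,\pm y+j/2)$ with $t\in\R$ and $j\in\Z$. We first deform $\lambda$ to $1$.

The supremum norm on $\R^2$ induces an $\mathcal A$-invariant distance on $\Kb$ of diameter $\frac12$. Two distinct points at distance less than $\frac12$ are joined by a unique straight segment of norm less than $\frac12$. Push them apart symmetrically along its line until their distance is $\frac12$. This is an $(\mathcal A\times S_2)$-equivariant deformation retraction of $F_2(\Kb)$ onto a compact polyhedron of dimension $3$. Dividing by $\mathcal A$ and lifting to $\T$, we obtain a spine of dimension $2$.
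\end{proof}

\section{The Bredon cohomological dimension of $G(S,n)$}\label{sec:mcg}

For a finite subgroup $L$ of $G$, set $m(L)=\dim\T^L$. We use the classical fact that $WL$ embeds in the mapping class group of the quotient orbifold; see~\cite[Section~2]{C4} for the non-orientable case.

\begin{prop}\label{prop:orb}
Let $n=0$ and $e=-\chi(S)$. Set $\eta=2$ if $S$ is orientable, and $\eta=1$ otherwise. Then for every finite subgroup $L$ of $G$,
\[
m(L)\leq\frac{4e}{|L|}+\eta\qquad\text{and}\qquad v(L)\leq\frac{2e}{|L|}+\frac\eta2.
\]
\end{prop}

\begin{proof}
Let $O$ be the underlying surface of the orbifold $S/L$. Suppose that it has $k$ cone points, $l$ corners and $b$ boundary circles, of which $b'$ contain a corner. Then $\chi(O)\leq\eta$, and the Riemann--Hurwitz formula gives
\begin{equation}\label{eq:rh}
\frac e{|L|}\geq-\chi(O)+\frac k2+\frac l4.
\end{equation}
The first inequality follows, since $m(L)=-3\chi(O)+2k+l$~\cite[Chapter~13]{Th}.

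Let $\widehat O$ be the closed surface obtained by capping the boundary circles. The mapping class group of the orbifold is virtually an extension of a subgroup of $G(\widehat O,k+b)$ by a group of boundary twists, which is Abelian of rank at most $b'$. First suppose that $k+b>\chi(\widehat O)$. If $\widehat O\neq\St$, then~\eqref{eq:vcd} and~\eqref{eq:rh} give $v(L)\leq k-2\chi(O)\leq 2e/|L|$. If $\widehat O=\St$, they give
\[
v(L)\leq b'+k+b-3\leq\frac{2e}{|L|}+1-\frac l2-(b-b').
\]
If in addition $S$ is non-orientable then $b\geq1$, so $l\geq1$ or $b>b'$, and the inequality follows.

In the remaining cases, $O$ is a disc with $k\leq1$, or a M\"obius band or an annulus with $k=0$. For the first two, $v(L)=0$. For the annulus, $v(L)\leq1$, and there is a corner, so $2e/|L|\geq\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cd}]
By~\eqref{eq:vcd}, it suffices to show that $\pcd G\leq d(S,n)$. This holds in the cases of Proposition~\ref{prop:low}, and also for $(\rp,2)$, where $G$ is finite.

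\medskip\noindent(a) \emph{The sphere, the torus, and the orientable surface of genus $2$ with $n=0$.} Let $S=\St$ or $\To$. For a suitable $\Gamma$, the quotient $\T/\Gamma$ is a smooth affine variety of complex dimension $d(S,n)$: it is obtained from a point or an affine modular curve by iterated fibrations in punctured curves. The finite group $G/\Gamma$ acts by holomorphic and antiholomorphic maps, and both kinds preserve plurisubharmonicity. Average a strictly plurisubharmonic exhaustion function, and approximate it by an invariant Morse function~\cite{Ws}. As in the theorem of Andreotti and Frankel~\cite{AF}, the indices are at most $d(S,n)$. Equivariant Morse theory now gives a model of that dimension.

If $S$ is orientable of genus $2$ then $G(S,0)$ is an extension of $G(\St,6)$ by $\Z_2$, so it has a model of dimension $3$.

\medskip\noindent(b) \emph{The Klein bottle.} In the notation of Section~\ref{sec:low}, the coordinate $x$ defines an $\mathcal A$-equivariant circle bundle $\Kb\to\R/\Z$. The subset of $\T$ on which the marked points occupy exactly $j$ fibres is a submanifold of codimension $n-j$.

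Finitely many distinct points on a circle may be moved canonically to equally spaced positions: vary the gaps linearly, keeping the sum of the displacements equal to zero. Do this to the $j$ fibres and to the points in each fibre, and deform $\lambda$ to $1$. The resulting equivariant retract has one parameter for each fibre and one for the base, less one for $\mathcal A$, so it has dimension $j$. By Proposition~\ref{prop:strata}(b), $\pcd G\leq n$.

\medskip\noindent(c) \emph{The projective plane, with $n=5$ or $6$.} We apply Proposition~\ref{prop:strata}(b) to an $(SO(3)\times S_n)$-invariant stratification of $F_n(\rp)$.

The collinear configurations have codimension $n-2$, and those with exactly $n-1$ collinear points have codimension $n-3$. By equalising the gaps on the line, and moving the remaining point to its pole, we retract both of these strata onto finitely many orbits.

Every other configuration contains a projective frame. These configurations form an open semi-algebraic set that is invariant under $PGL_3(\R)\times S_n$. Split it into finitely many invariant submanifolds $Z$ on which the set of collinear triples is locally constant, by repeatedly removing the top-dimensional smooth locus with this property. On each $Z$, the action of $PGL_3(\R)$ is free and proper. So
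\[
Z/SO(3)\longrightarrow Z/PGL_3(\R)
\]
is a bundle whose fibre is a five-dimensional symmetric space of non-positive curvature, and $S_n$ acts on it by fibrewise isometries. The barycentre of the translates of any section is an equivariant section, and we may retract onto it along geodesics. For these strata, $q_i+j_i=(2n-3)-5\leq n-2$. Hence $\pcd G\leq n-2$.

\medskip\noindent(d) \emph{The projective plane, with $n\geq7$.} A finite subgroup $L$ is realised in $SO(3)$. Among the marked points, a free orbit contributes two parameters to $\T^L$, an orbit of $|L|/2$ mirror points contributes one, and any other orbit contributes none. So $m(L)\leq2n/|L|$. Proposition~\ref{prop:delta}(a) then gives $\delta(L)\leq n-4$ if $|L|\geq4$, and $\delta(L)\leq n-3$ if $|L|=3$.

If $|L|=2$, the quotient is a disc with at most $\lfloor n/2\rfloor+1$ distinguished interior points. The Artin braid group on $r$ strings has cohomological dimension $r-1$, so $v(L)\leq\lfloor n/2\rfloor\leq n-3$. Two applications of Proposition~\ref{prop:delta}(b) give $\delta(L)\leq n-3$, and then $\delta(1)\leq n-2$.

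\medskip\noindent(e) \emph{The case $n=0$ and $e=-\chi(S)\geq3$.} Here $d(S,0)=2e-1$, and $\eta\leq e-2$. We use Propositions~\ref{prop:delta} and~\ref{prop:orb}.
\begin{enumerate}[(i)]
\item If $|L|\geq8$ then $m(L)\leq e/2+\eta<2e-3$, so $\delta(L)\leq2e-4$.
\item If $|L|\geq5$ then $m(L)\leq4e/5+\eta<2e-2$, so $\delta(L)\leq2e-3$.
\item If $|L|=4$ then $v(L)\leq e-1$, so $\delta(L)\leq2e-3$ by~(i).
\item If $|L|=2$ or $3$ then $v(L)\leq 3e/2-1$, so $\delta(L)\leq2e-2$ by~(ii) and~(iii).
\end{enumerate}
It follows that $\delta(1)\leq2e-1$, and so $\pcd G\leq 2e-1$.

\medskip\noindent(f) \emph{The case $(N_4,0)$.} We must show that $\pcd G\leq3$. A point of $\T$ determines a curve $C$ of genus $3$ with a free antiholomorphic involution. If $C$ is hyperelliptic, its hyperelliptic involution descends to an element $\iota$ of $G$. The quotient of $N_4$ by $\iota$ is then a projective plane or a disc, with four cone points. So $\T^\iota$ has dimension $5$, and $W\langle\iota\rangle$ embeds in $G(\rp,4)$ or in $G(\St,5)$. By Proposition~\ref{prop:low}, $N_G(\langle\iota\rangle)$ has a model of dimension $2$.

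The hypersurfaces $\T^\iota$ are connected and form a locally finite family. They are disjoint, because the hyperelliptic involution of a curve is unique. Since $\T$ is simply connected, their dual graph is a tree. By Proposition~\ref{prop:strata}(a), applied to the barycentric subdivision of this tree, it suffices to prove that $\pcd G_0\leq3$, where $G_0$ is the stabiliser of a complementary component $U$.

Let $L$ be a finite subgroup of $G_0$. We claim that it fixes a point of $U$. If it fixes a point outside $U$, it preserves the hypersurface $\T^\iota$ bounding $U$ that contains this point or separates it from $U$. So $\langle L,\iota\rangle$ is finite, and it fixes a point of $\T^\iota$. As $L$ preserves the side containing $U$, it fixes the normal direction at this point, and the claim follows.

Thus $L$ acts on a smooth real plane quartic without real points, and it embeds in $PGL_3(\R)$. We may conjugate it into $SO(3)$, where it preserves the quartic form, since this form has constant sign. A quartic form that is invariant under a rotation of order at least $5$ is invariant under all rotations about the same axis, and this is impossible as $\operatorname{Aut}C$ is finite. So $L$ is isomorphic to a subgroup of $S_4$.

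By Proposition~\ref{prop:orb}, $v(L)\leq2$ if $|L|=2$, $v(L)\leq1$ if $3\leq|L|\leq8$, and $v(L)=0$ if $|L|\geq12$. These bounds also hold for normalisers in $G_0$. Counting prime factors, we see that
\begin{equation}\label{eq:three}
v(L)+h(K,L)\leq3
\end{equation}
for all $K\subset L$, except perhaps when $K=1$ and $L$ is $S_4$ or is dihedral of order $8$.

In the dihedral case, $(1,L)$ is contractible, since every maximal subgroup contains the centre. For $S_4$, the subgroups of order $2$, $3$ and $4$ form a graph. We obtain $(1,S_4)$ from it by coning off the posets $(1,L')$ for the maximal subgroups $L'$, which are dihedral of order $8$, or isomorphic to $S_3$ or $A_4$. Each of these posets has contractible components. So $(1,S_4)$ has the homotopy type of a graph, and $h(1,S_4)\leq3$. Hence~\eqref{eq:three} always holds, and $\pcd G_0\leq3$ by Proposition~\ref{prop:delta}(c).

\medskip\noindent(g) \emph{The case $\chi(S)<0$ and $n\geq1$.} By the previous cases, Theorem~\ref{th:trade} and Proposition~\ref{prop:low}, $G(S,0)$ has a model $B$ of dimension $d(S,0)$. Let $G$ act on $B$ using the Birman exact sequence
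\[
1\longrightarrow B_n(S)\longrightarrow G\longrightarrow G(S,0)\longrightarrow1.
\]
We have $d(S,n)=d(S,0)+n+1$. By Proposition~\ref{prop:strata}(a), it thus suffices to show that $\pcd G_L\leq n+1$, where $G_L$ is the preimage of a finite subgroup $L$ of $G(S,0)$.

Let $\Phi$ be the fibre of $\T\to\T(S,0)$ over a point fixed by $L$. It is the universal cover of $F_n(S)$, and the action of $G_L$ covers that of $L\times S_n$. If $H\subset G_L$ is finite then $\Phi^H$ is the fibre of the bundle $\T^H\to\T(S,0)^H$, so it is contractible. Hence $\Phi$ is a model for $G_L$.

Suppose that an element $(f,\pi)\in L\times S_n$ of prime order fixes a configuration. Then $f\neq1$. Each non-trivial cycle of $\pi$ contributes two parameters to the fixed set, and each fixed index contributes at most one. So $\dim\Phi^H\leq n$ if $H\neq1$. By the Fadell--Neuwirth fibrations, $P_n(S)$ is an iterated extension of $\pi_1(S)$ by $n-1$ free groups, so $\vcd G_L\leq n+1$. Parts~(a) and~(b) of Proposition~\ref{prop:delta} now give $\pcd G_L\leq n+1$. This exhausts the cases.
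\end{proof}

We conclude by deducing the main results.

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:gd}]
If $d(S,n)\geq\min(3,\dim\T-1)$ then Theorems~\ref{th:trade} and~\ref{th:cd} give a spine of dimension at most $d(S,n)$. By~\eqref{eq:vcd}, the other pairs $(S,n)$ are exactly those of Proposition~\ref{prop:low}. In all cases, the dimension of the spine is at least $\vcd G=d(S,n)$.

This spine is a cocompact model for every finite-index subgroup of $G$. By~\eqref{eq:braid}, it is also a cocompact model for the full and pure braid groups of $\St$ and $\rp$. All of these groups have virtual cohomological dimension $d(S,n)$, so none of them has a model of smaller dimension.
\end{proof}

\end{document}
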